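\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\II{\mathrm{II}}
\def\hb{\bar h}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{On total mean curvature and the minimality of the sphere\\ for the Canham--Helfrich energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every embedded topological sphere $\Sigma\subset\R^3$ satisfies
\[
\int_\Sigma H\,dA\;\geqslant\;\sqrt{4\pi A(\Sigma)}\,\Big(2-\frac1{4\pi}\int_\Sigma H^2dA\Big),
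\]
with equality only for round spheres. No convexity or symmetry is assumed, and $H$ may change sign. As a consequence, for a spontaneous curvature $H_0\leqslant0$, the round sphere of radius $\rho$ minimizes the Canham--Helfrich energy among embedded spheres of the same area if and only if $H_0\rho\geqslant-\frac12$. We also find the optimal constant in the De Lellis--M\"uller estimate for nearly umbilical surfaces. Finally, a closed embedded surface of any genus has positive total mean curvature if its Willmore energy is at most $8\pi$, and this threshold is optimal.
\end{abstract}

{\bf keywords :} Total mean curvature, Minkowski inequality, Canham--Helfrich energy, Willmore energy, nearly umbilical surfaces

\section{Introduction}

Let $\Sigma\subset\R^3$ be a smooth closed connected embedded surface, and let $H=\frac12(\kappa_1+\kappa_2)$ be its mean curvature for the outer normal. We write
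\[
A=\int_\Sigma dA,\qquad T=\int_\Sigma H\,dA,\qquad M=\int_\Sigma|H|\,dA,\qquad W=\int_\Sigma H^2dA,\qquad \rho=\sqrt{A/4\pi}.
\]
If $\Sigma$ is convex, Minkowski's inequality \cite{Minkowski} states that
\begin{equation}\label{minkowski}
T\geqslant\sqrt{4\pi A}.
\end{equation}

Dalphin, Henrot, Masnou and Takahashi \cite{DHMT} studied \eqref{minkowski} without convexity. Their motivation was the Canham--Helfrich energy of a vesicle with spontaneous curvature $H_0$, and the problem
\begin{equation}\label{helfrich}
\inf_{A(\Sigma)=A_0}\mathcal E(\Sigma),\qquad \mathcal E(\Sigma)=\int_\Sigma(H-H_0)^2dA=W-2H_0T+H_0^2A,
\end{equation}
posed among surfaces of spherical topology. Since $W\geqslant4\pi$, the round sphere solves \eqref{helfrich} for all $H_0<0$ in any class where \eqref{minkowski} holds. They found such a class, the axiconvex surfaces, but they also showed that $T$ is not bounded from below at fixed area. So the two terms of $\mathcal E$ cannot be minimized separately. One has to know how much Willmore energy it costs to decrease $T$.

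\medskip
Two other questions raised in \cite{DHMT} have since been answered. Li and Li \cite{LiLi} proved that $M\geqslant\sqrt{4\pi A}$ for all closed embedded surfaces; see also \cite{Sharp,MeanWidth}, and Topping's lower bound for $M$ in terms of the mean width \cite{Topping}. Scharrer and West \cite{ScharrerWest} found axisymmetric spheres with $T<0$. Neither result decides Problem \eqref{helfrich}, which involves the signed quantity $T$. For that quantity, \eqref{minkowski} fails arbitrarily close to the round sphere \cite{Glaudo,CEK}. Lower bounds with non-explicit constants are known for nearly umbilical surfaces \cite{DLM,KuwertScheuer,CEK}, and sufficient conditions for $T>0$ are given in \cite{RuppScharrer,ScharrerWest}. The existence of minimizers for $\mathcal E$ in a class of weak immersions is studied in \cite{MondinoScharrer}.

\medskip
Our main result gives the best linear bound for $T/\sqrt A$ in terms of $W$, and settles when the sphere solves \eqref{helfrich} for negative $H_0$.

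\begin{theorem}\label{thm_main}
Let $\Sigma\subset\R^3$ be a smooth embedded surface diffeomorphic to $\S^2$. Then
\begin{equation}\label{main}
\frac{W}{4\pi}+\frac{T}{\sqrt{4\pi A}}\geqslant2,
\end{equation}
with equality if and only if $\Sigma$ is a round sphere. Consequently, if $\rho_0=\sqrt{A_0/4\pi}$ and $-\frac12\leqslant H_0\rho_0\leqslant1$, the round sphere is the unique minimizer of \eqref{helfrich} among such surfaces. If $H_0\rho_0<-\frac12$, it is not a minimizer.
\end{theorem}

The range $0\leqslant H_0\rho_0\leqslant1$ is elementary and is included for completeness. Inequality \eqref{main} has a second, degenerate, case of equality: two copies of a sphere joined by a vanishing neck, for which $W=8\pi$ and $T=0$. This double sphere is responsible for the value $-\frac12$.

\medskip
Let $\II$ be the second fundamental form and $\mathring\II$ its trace-free part. De Lellis and M\"uller \cite{DLM} proved that $\|\II-\rho^{-1}\mathrm{Id}\|_{L^2}\leqslant C\|\mathring\II\|_{L^2}$ with a universal constant $C$. To our knowledge, explicit constants in estimates of this kind were known only under additional assumptions, such as convexity \cite{Perez} or outward minimality \cite{AFM}.

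\begin{corollary}\label{coro_DLM}
Every smooth closed connected embedded surface in $\R^3$, of any genus, satisfies
\[
\|\II-\rho^{-1}\mathrm{Id}\|_{L^2(\Sigma)}\leqslant2\,\|\mathring\II\|_{L^2(\Sigma)},
\]
and the constant $2$ is optimal.
\end{corollary}

Theorem \ref{thm_main} follows from two inequalities involving the convex hull of $\Sigma$. We denote by $\hb$ half of its mean width, so that $\hb$ is the radius when $\Sigma$ is a round sphere.

\begin{theorem}\label{thm_width}
Every smooth closed connected embedded surface in $\R^3$ satisfies
\begin{equation}\label{width}
M\leqslant\hb\,W\qquad\text{and}\qquad T\geqslant\hb\,(8\pi-W).
\end{equation}
In each inequality, equality holds only for round spheres. In particular, $T>0$ whenever $W\leqslant8\pi$.
\end{theorem}

\begin{theorem}\label{thm_area}
Every smooth embedded surface in $\R^3$ diffeomorphic to $\S^2$ satisfies
\begin{equation}\label{area}
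4\pi A\leqslant(M+T-4\pi\hb)^2+(M-4\pi\hb)^2.
\end{equation}
\end{theorem}

For convex surfaces $M=T=4\pi\hb$, and \eqref{area} reduces to \eqref{minkowski}. The second square accounts for an inner layer of the surface. All these statements are sharp.

\begin{theorem}\label{thm_sharp}
For each $r\in\,]0,1[$ there is a sequence of smooth embedded spheres along which
\[
\hb\to1,\quad A\to4\pi(1+r^2),\quad T\to4\pi(1-r),\quad M\to4\pi(1+r),\quad W\to8\pi.
\]
Moreover, for every $\varepsilon>0$ there is a smooth embedded sphere with $W<8\pi+\varepsilon$ and $T<0$.
\end{theorem}

Along these sequences \eqref{area} becomes an equality, and so do \eqref{main} and \eqref{width} as $r\to1$. By approximation in $C^1\cap W^{2,2}$, all our inequalities extend to the $C^{1,1}$-surfaces considered in \cite{DHMT}.

\medskip
Let us indicate the origin of the methods. The first inequality in \eqref{width} is proved by the Alexandrov--Bakelman--Pucci technique, used for isoperimetric inequalities by Cabr\'e \cite{Cabre} and on submanifolds by Brendle \cite{Brendle}. A related bound, with the circumradius in place of $\hb$, is due to M\"uller and R\"oger \cite{MullerRoger}. The other estimates come from the height functions of $\Sigma$. The idea of adding the heights of peaks, subtracting those of merging saddles, and applying the operator $\Delta+2$ of the Gauss sphere is due to Li and Li \cite{LiLi}, and Corollary \ref{coro_plus} below is contained in their work. We also follow the pockets of the surface, and we pair each peak or pocket with its own saddle, as in persistent homology \cite{ELZ}. The new step is an integration by parts along each pair, which bounds the area.

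\medskip
Table \ref{table1} collects the results and the case that we leave open. Section \ref{sec_not} fixes the notation. Theorems \ref{thm_width} and \ref{thm_area} are proved in Sections \ref{sec_width} and \ref{sec_area}. We deduce Theorem \ref{thm_main} and Corollary \ref{coro_DLM} in Section \ref{sec_main}. The examples of Theorem \ref{thm_sharp} are constructed in Section \ref{sec_sharp}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Embedded surfaces}&\textbf{Assertion}&\textbf{Proof}\\
\hline
convex or axiconvex&$T\geqslant\sqrt{4\pi A}$&See \cite{Minkowski}, \cite{DHMT}\\
any genus&$M\geqslant\sqrt{4\pi A}$&See \cite{LiLi}\\
\hline
genus zero&$T\geqslant\rho\,(8\pi-W)$&Theorem \ref{thm_main}\\
genus zero, $H_0\leqslant0$&the sphere minimizes $\mathcal E$ iff $H_0\rho_0\geqslant-\frac12$&Theorem \ref{thm_main}\\
any genus&$T\geqslant\hb\,(8\pi-W)$&Theorem \ref{thm_width}\\
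any genus&$\|\II-\rho^{-1}\mathrm{Id}\|_{L^2}\leqslant2\|\mathring\II\|_{L^2}$&Corollary \ref{coro_DLM}\\
any genus&the sphere minimizes $\mathcal E$ if $-\frac\pi8\leqslant H_0\rho_0\leqslant1$&Remark \ref{rem_genus}\\
\hline
positive genus, $W<8\pi$&$T\geqslant\rho\,(8\pi-W)$&\textbf{open}\\
\hline
\end{tabular}
\caption{lower bounds for the total mean curvature and their consequences.}
\label{table1}
\end{table}

\section{Definitions and notation}\label{sec_not}

Surfaces are smooth, closed, connected and embedded. The outer unit normal is $\nu$, and $\II=d\nu$, $H=\frac12\tr\II$, $K=\det\II$. We write $s_+=\max(s,0)$ and $s_-=\max(-s,0)$. Recall Willmore's inequality $W\geqslant4\pi$, where equality holds only for round spheres.

Let $x^\top$ be the tangential part of the position vector. We have $\nabla x^\top=\mathrm{Id}-(x\cdot\nu)\II$ and $\nabla(x\cdot\nu)=\II x^\top$, and $\mathrm{cof}\,\II$ is divergence-free. Integrating the divergences of $x^\top$, $(\mathrm{cof}\,\II)x^\top$ and $(x\cdot\nu)(\mathrm{cof}\,\II)x^\top$ gives
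\begin{equation}\label{formulas}
T=\int_\Sigma K\,x\cdot\nu\,dA,\qquad A=\int_\Sigma H\,x\cdot\nu\,dA=\int_\Sigma K\Big((x\cdot\nu)^2-\frac12|x^\top|^2\Big)dA.
\end{equation}

On the unit sphere $\S^2$ we set $L=\Delta+2$ and $\langle g\rangle=\frac1{4\pi}\int_{\S^2}g\,dz$. If $g$ is Lipschitz, with components $g_k$ in spherical harmonics of degree $k$, then
\begin{equation}\label{wirtinger}
Q(g):=\Big\langle g^2-\frac12|\nabla g|^2\Big\rangle=\langle g\rangle^2-\sum_{k\geqslant2}\Big(\frac{k(k+1)}2-1\Big)\langle g_k^2\rangle\leqslant\langle g\rangle^2.
\end{equation}

For $z\in\S^2$, the height function on $\Sigma$ is $f_z(x)=x\cdot z$. The support function of the convex hull is $h(z)=\max_\Sigma f_z$, and $\hb=\langle h\rangle$. The critical points of $f_z$ are the points where $\nu=\pm z$. At such a point we put $H_z=(\nu\cdot z)H$. A critical point $x$ with $K\neq0$ depends smoothly on $z$. Its critical value $c_x(z)=x\cdot z$ satisfies $\nabla c_x=x-c_xz$, and $\nabla^2c_x+c_x\mathrm{Id}$ is the inverse of $(\nu\cdot z)\II$. Hence
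\begin{equation}\label{branch}
\nabla c_x=x^\top,\qquad Lc_x=\frac{2H_z}{K},\qquad dz=|K|\,dA.
\end{equation}

\begin{definition}\label{def_generic}
We call $\Sigma$ generic if $\{K=0\}$ has zero area, the number of critical points of $f_z$ is bounded independently of $z$, and there is a finite set $F=-F\subset\S^2$ such that each $z\notin F$ is of one of the following kinds.
\begin{itemize}
\item[(i)] Regular: $f_z$ is a Morse function with distinct critical values.
\item[(ii)] Tie: $f_z$ is a Morse function, and exactly one pair of critical points share a value.
\item[(iii)] Fold: the critical values are distinct and exactly one critical point is degenerate. Near it, in coordinates depending smoothly on $z$, the family reads $c(z)+X^3-\lambda(z)X\pm Y^2$ with $d\lambda\neq0$.
\end{itemize}
\end{definition}

Generic surfaces are dense in the $C^\infty$ topology. This is the transversality theorem for the family of height functions, due to Looijenga \cite{Looijenga}; see also \cite{Wall}. Ties and folds form smooth curves in $\S^2\setminus F$. Since $A$, $T$, $M$, $W$ and $\hb$ are continuous under $C^2$ convergence, it is enough to prove non-strict inequalities between them for generic surfaces.

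\section{Proof of Theorem \ref{thm_width}}\label{sec_width}

We first bound $M$ from above, and then $M+T=2\int_\Sigma H_+\,dA$ from below.

\subsection{An upper bound for the total absolute mean curvature}

\begin{proposition}\label{prop_ABP}
We have $M\leqslant\hb W$, with equality only for round spheres.
\end{proposition}

\begin{proof}
Set $\lambda=M/W>0$. The function $2|H|-2\lambda H^2$ is Lipschitz and has integral zero. So there is $u\in C^2(\Sigma)$ with
\[
\Delta_\Sigma u=2|H|-2\lambda H^2.
\]
Define $\varphi(z)=\max_{x\in\Sigma}(x\cdot z-u(x))$ on $\S^2$. This is the restriction of a convex function on $\R^3$. By Alexandrov's theorem it has a second-order expansion at almost every point. Its distributional Laplacian is the sum of the pointwise one, denoted by $\{\Delta\varphi\}$, and of a non-negative measure. In particular $\langle\{\Delta\varphi\}\rangle\leqslant0$.

\medskip
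\noindent\textbf{Step 1:} a pointwise inequality.

Let $z$ be a point of second-order differentiability, and let $x$ realize the maximum. Take a unit vector $\eta\perp z$ and a vector $v\in T_x\Sigma$, and set $z_s=z\cos s+\eta\sin s$ and $x_s=\exp_x(sv)$. The inequality $\varphi(z_s)\geqslant x_s\cdot z_s-u(x_s)$ is an equality at $s=0$. Expanding it, and using that $x$ is a critical point of $f_z-u$, we find
\[
\nabla\varphi\cdot\eta=x\cdot\eta,\qquad\nabla^2\varphi(\eta,\eta)+x\cdot z\geqslant2\,v\cdot\eta-B(v,v),\qquad B=\nabla^2u+(\nu\cdot z)\II.
\]
Put $y=|\nu(x)\cdot z|$. By the equation for $u$,
\[
\tr B\leqslant2(1+y)|H|-2\lambda H^2\leqslant\frac{(1+y)^2}{2\lambda}.
\]
Choose orthonormal bases $(e_1,e_2)$ of $T_x\Sigma$ and $(\eta_1,\eta_2)$ of $z^\perp$ with $e_1=\eta_1$ and $e_2\cdot\eta_2=y$. Take $\eta=\eta_i$ and $v=\kappa e_i$, where $\kappa=2\lambda/(1+y)$, and sum over $i$. We obtain
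\begin{equation}\label{pointwise}
\{\Delta\varphi\}(z)+2\,x\cdot z\geqslant2\kappa(1+y)-\kappa^2\tr B\geqslant2\lambda.
\end{equation}
Since $x\cdot z\leqslant h(z)$, averaging over $\S^2$ gives $\hb\geqslant\lambda$.

\medskip
\noindent\textbf{Step 2:} the equality case.

If $\hb=\lambda$, then $\Delta\varphi$ has no singular part. Moreover, for almost every $z$, equality holds in \eqref{pointwise} and $x\cdot z=h(z)$. At such points where $h$ is differentiable, $\nabla h=x-(x\cdot z)z=\nabla\varphi$. Thus $h-\varphi$ is constant and $Lh=2\lambda$, so $h-\lambda$ is a linear function and the convex hull is a ball. Its extreme points belong to $\Sigma$. As $\Sigma$ is connected, it is the boundary of that ball.
\end{proof}

\subsection{Peaks and pockets}

Let $\Sigma$ be generic and let $z$ be regular. A saddle $q$ of $f_z$ is called \emph{merging} if its two ascending directions lead into different components of $\{f_z>c_q\}$. Name these components $C_1$ and $C_2$ so that $\max_{C_1}f_z<\max_{C_2}f_z$, and let $p$ be the highest point of $C_1$. We call $(p,q)$ a \emph{bar}, of length $\ell_q=c_p-c_q$. As the level decreases, a component of the superlevel set appears at each local maximum and two components are joined at each merging saddle. Hence every local maximum, except the global one, belongs to exactly one bar.

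\begin{lemma}\label{lem_sign}
For every bar $(p,q)$ we have $\nu(p)=\nu(q)$.
\end{lemma}

\begin{proof}
The surface $C_1$ is connected, bounded and properly embedded in the half-space $\mathbb H=\{x\cdot z>c_q\}$. It therefore divides $\mathbb H$ into two components. One of them, $U$, is bounded, and its points have height at most $c_p$. At $p$, the vector $z$ points out of $U$.

Near $q$, the surface $\Sigma$ is a graph over $z^\perp$. The points of $\mathbb H$ near $q$ that lie above this graph form a connected set $E$, adjacent to both $C_1$ and $C_2$. If $E\subset U$, then $C_2\subset U$, which is impossible because $C_2$ reaches higher than $p$. So the upward normal also points out of $U$ at the points of $C_1$ near $q$. Along $C_1$, the normal $\nu$ points either always into $U$ or always out of $U$. Thus $\nu(p)\cdot z$ and $\nu(q)\cdot z$ have the same sign.
\end{proof}

A bar is a \emph{peak} (sign $+$) if $\nu(p)=z$, and a \emph{pocket} (sign $-$) if $\nu(p)=-z$. Let $P(z)$ and $D(z)$ be the total lengths of the peaks and of the pockets. Let $\mathcal U(z)$ be the set of all local maxima and merging saddles of $f_z$. At the global maximum $\nu=z$, so Lemma \ref{lem_sign} gives
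\begin{equation}\label{phi}
\phi^+:=\sum_{\substack{x\in\mathcal U(z)\\ \nu(x)=z}}\sgn K(x)\,c_x=h+P,\qquad
\phi^-:=\sum_{\substack{x\in\mathcal U(z)\\ \nu(x)=-z}}\sgn K(x)\,c_x=D.
\end{equation}
We shall also use the vector field
\[
J=\sum_{\text{bars }(p,q)}\ell_q\,\nabla c_q.
\]
The functions $\phi^\pm$ and the field $J$ are smooth on the regular set, where $\nabla\phi^\pm$ and $J$ are bounded. Braces $\{\cdot\}$ denote derivatives computed pointwise on that set. By \eqref{branch},
\begin{equation}\label{ac}
\{L\phi^\pm\}=\sum_{\substack{x\in\mathcal U(z)\\ \nu(x)=\pm z}}\frac{2H_z}{|K|},\qquad
\{\dv J\}=\sum_{\text{bars}}\Big(\nabla\ell_q\cdot\nabla c_q-2\ell_qc_q-\frac{2\ell_qH_z}{|K|}\Big).
\end{equation}
These functions are integrable, because $dz=|K|\,dA$.

Let $\Gamma$ be the set of ties across which the set of merging saddles changes. If $a$ and $b$ are the two tied critical points, we define on $\Gamma$ the measure $\sigma=|\nabla(c_a-c_b)|\,\mathcal H^1$.

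\begin{lemma}\label{lem_walls}
The following properties hold.
\begin{enumerate}
\item The lengths of the bars of a given sign, listed in decreasing order and completed by zeros, extend to Lipschitz functions on $\S^2$.
\item At a point $z\in\Gamma$, the tied points $a,b$ are saddles with the same normal. They take turns as the lower end of one bar, whose length at $z$ we denote by $\ell_\Gamma(z)$.
\item The measure $\sigma$ is finite. If $\sigma^\pm$ is its restriction to the points where that bar has sign $\pm$, then
\begin{equation}\label{integrated}
2\int_{\S^2}\phi^\pm dz=\int_{\S^2}\{L\phi^\pm\}\,dz-\sigma^\pm(\Gamma),\qquad
-\int_{\S^2}\{\dv J\}\,dz\leqslant\int_\Gamma\ell_\Gamma\,d\sigma.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We examine folds and ties in turn, and then remove the finite set $F$.

\medskip
\noindent\textbf{Step 1:} folds.

Across a fold, two critical points appear at the same point, at a height distinct from the other critical values. The other bars vary smoothly. If the new points are a minimum and a saddle, the saddle is not merging, since its ascending directions are connected around the small basin. If they are a maximum $p$ and a saddle $q$, they form a bar. As $z$ approaches the fold, both $\ell_q$ and $|\nabla\ell_q|\leqslant|p-q|$ tend to zero. In both cases the lists of lengths, $\nabla\phi^\pm$ and $J$ are continuous across the fold. Since the pointwise divergences are integrable, $\Delta\phi^\pm$ and $\dv J$ have no singular part there.

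\medskip
\noindent\textbf{Step 2:} ties.

Near a tie between $a$ and $b$, all critical points move smoothly. The tie is the curve $c_a=c_b$, on which $|\nabla(c_a-c_b)|=|a-b|\neq0$. For a saddle $q\notin\{a,b\}$, the property of being merging does not change and $\ell_q$ is continuous. The same is true for $q=a$ if $b$ is a local extremum, because $b$ only creates a small separate component or a small hole. So we may assume that $a$ and $b$ are both saddles. View them as two edges of a graph whose vertices are the components of the superlevel set at the tie. There are three cases.

\smallskip
(a) One edge is a loop, or the edges have no common vertex. Then neither saddle affects the other, and all the quantities above are continuous.

\smallskip
(b) Both edges join the same two distinct vertices. Then the higher saddle is merging and the lower one is not. This is the only case where $z\in\Gamma$. The length of the bar is continuous. By Lemma \ref{lem_sign}, $a$ and $b$ have the same normal as its top. If the bar has sign $\pm$, then $\phi^\pm$ contains the term $-\max(c_a,c_b)$, and $J$ contains the term $\ell\,\nabla\max(c_a,c_b)$. The singular parts of $\Delta\phi^\pm$ and of $\dv J$ are therefore $-\sigma$ and $\ell_\Gamma\sigma$.

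\smallskip
(c) The edge $a$ joins $V_0$ to $V_1$ and the edge $b$ joins $V_0$ to $V_2$, the three vertices being distinct. Both saddles are merging on both sides, so $\phi^\pm$ is smooth. Let $t_i$ be the height of the top of $V_i$ above the tied level. The limiting values of $\ell_a$ are
\[
\min(t_0,t_1)\ \text{ from the side }c_a>c_b,\qquad\min(\max(t_0,t_2),t_1)\ \text{ from the side }c_a<c_b.
\]
On both sides the two bars end at the two lowest of the three tops. So $\ell_a+\ell_b$ and the lists of lengths of each sign are continuous. When we cross from $c_a<c_b$ to $c_a>c_b$, the field $J$ jumps by $[\ell_a]\,\nabla(c_a-c_b)$, and the jump $[\ell_a]$ is non-positive. The singular part of $\dv J$ is therefore non-positive.

\medskip
\noindent\textbf{Step 3:} conclusion.

We have proved the second assertion. The ordered lengths are continuous on $\S^2\setminus F$ and their gradients are bounded by the diameter of $\Sigma$, which gives the first. We have also shown that, in the sense of distributions on $\S^2\setminus F$,
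\[
L\phi^\pm=\{L\phi^\pm\}-\sigma^\pm,\qquad\dv J\leqslant\{\dv J\}+\ell_\Gamma\sigma.
\]
Test these relations with cut-off functions $\chi_j$ that vanish near $F$, increase to $1$, and satisfy $\int|\nabla\chi_j|\to0$. As $\nabla\phi^\pm$ and $J$ are bounded, we obtain the third assertion.
\end{proof}

\begin{corollary}[see \cite{LiLi}]\label{coro_plus}
Every surface satisfies $M+T\geqslant8\pi\hb$.
\end{corollary}

\begin{proof}
We may assume that $\Sigma$ is generic. By \eqref{phi}, \eqref{integrated}, \eqref{ac} and the area formula,
\[
8\pi\hb\leqslant2\int_{\S^2}\phi^+dz\leqslant\int_{\S^2}\sum_{\nu(x)=z}\frac{2H_+}{|K|}\,dz=2\int_\Sigma H_+\,dA=M+T.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_width}]
Corollary \ref{coro_plus} and Proposition \ref{prop_ABP} give $T\geqslant8\pi\hb-M\geqslant\hb(8\pi-W)$. Equality forces $M=\hb W$, so $\Sigma$ is then a round sphere.
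\end{proof}

\section{Proof of Theorem \ref{thm_area}}\label{sec_area}

Let $\Sigma$ be a generic surface diffeomorphic to $\S^2$, scaled so that $\hb=1$. We set
\begin{equation}\label{normalized}
a=\frac A{4\pi},\qquad m=\frac M{4\pi},\qquad t=\frac T{4\pi},
\end{equation}
and we must prove that $a\leqslant(m+t-1)^2+(m-1)^2$. Let $d=2R$ be the extrinsic diameter of $\Sigma$, and let $\ell^\pm$ be the supremum over regular $z$ of the lengths of the bars of sign $\pm$ (zero if there are none). Define
\[
\beta_+=\langle P\rangle,\quad\beta_-=\langle D\rangle,\quad\beta=\beta_++\beta_-,\quad\mathfrak d=1-Q(h),\quad\Lambda=\min(d,\ell^++\ell^-).
\]
The proof has three steps:
\begin{enumerate}
\item We express $t$ and $m$ in terms of the bars, and we bound $a$.
\item We show that long bars make $\beta_\pm$ large, and that a large diameter makes $\mathfrak d$ large.
\item We combine these estimates.
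\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm_area}]
\textbf{Step 1:} there is a number $\xi\geqslant0$ such that
\begin{equation}\label{three}
t=1+\beta_+-\beta_-,\qquad m=1+\beta+\xi,\qquad a\leqslant1-\mathfrak d+\beta^2+\Lambda\xi.
\end{equation}

Let $z$ be regular. If a saddle is not merging for $f_z$, its ascending directions lie on a simple closed curve which stays above the saddle elsewhere. By the Jordan curve theorem this curve separates the descending directions, so the saddle is merging for $f_{-z}$. The numbers of merging saddles of $f_z$ and of $f_{-z}$ are the numbers of maxima and of minima of $f_z$, each diminished by one. Since the Euler characteristic is $2$, they add up to the number of saddles. Hence each saddle is merging for exactly one of $f_z$ and $f_{-z}$. This is the only place where the topology of $\Sigma$ is used.

It follows that almost every $x\in\Sigma$ belongs to $\mathcal U(z)$ for exactly one $z$. We call it $z(x)$, and we write $\widehat H=H_{z(x)}$, so that $|\widehat H|=|H|$. For every integrable function $g$ on $\Sigma$,
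\begin{equation}\label{change}
\int_\Sigma g\,dA=\int_{\S^2}\sum_{x\in\mathcal U(z)}\frac{g(x)}{|K(x)|}\,dz.
\end{equation}
Applied to the first formula in \eqref{formulas}, this gives $T=\int(\phi^+-\phi^-)\,dz$, which is the first relation in \eqref{three}. Next, \eqref{ac}, \eqref{integrated} and \eqref{change} give
\[
\int_{\S^2}(\phi^++\phi^-)\,dz=\int_\Sigma\widehat H\,dA-\frac12\sigma(\Gamma).
\]
Since $|H|=\widehat H+2\widehat H_-$, the second relation holds with
\[
4\pi\xi=\frac12\sigma(\Gamma)+2\int_\Sigma\widehat H_-\,dA.
\]

We turn to the area. By \eqref{formulas}, \eqref{branch} and \eqref{change},
\[
A=\int_{\S^2}\sum_{x\in\mathcal U(z)}\sgn K(x)\Big(c_x^2-\frac12|\nabla c_x|^2\Big)dz.
\]
The global maximum contributes $4\pi Q(h)$. For a bar $(p,q)$ we substitute $c_p=c_q+\ell_q$. Its contribution to the integrand is then
\[
\Big(\ell_q^2-\frac12|\nabla\ell_q|^2\Big)+\big(2\ell_qc_q-\nabla\ell_q\cdot\nabla c_q\big).
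\]
Let $\ell_{(1)}\geqslant\ell_{(2)}\geqslant\dots$ be the ordered lengths of all the bars. They are Lipschitz by Lemma \ref{lem_walls}. By \eqref{wirtinger}, the first brackets contribute
\[
4\pi\sum_kQ(\ell_{(k)})\leqslant4\pi\sum_k\langle\ell_{(k)}\rangle^2\leqslant4\pi\beta^2.
\]
By \eqref{ac}, the second brackets add up to $-\{\dv J\}-\sum_{\text{bars}}2\ell_qH_z/|K|$. Each length is at most $\Lambda$. So, by \eqref{integrated} and \eqref{change}, their contribution is at most
\[
\int_\Gamma\ell_\Gamma\,d\sigma+2\Lambda\int_\Sigma\widehat H_-\,dA.
\]
The merging saddles of $f_z$ and $f_{-z}$ are complementary. Therefore $\Gamma$ and $\sigma$ are invariant under $z\mapsto-z$. For $z\in\Gamma$, the bars of lengths $\ell_\Gamma(z)$ and $\ell_\Gamma(-z)$ start from the same pair of saddles, in opposite directions. They have opposite signs, and their lengths add up to at most $d$. Hence $\ell_\Gamma(z)+\ell_\Gamma(-z)\leqslant\Lambda$, and $\int\ell_\Gamma\,d\sigma\leqslant\frac12\Lambda\,\sigma(\Gamma)$. This proves the third relation in \eqref{three}.

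\medskip
\noindent\textbf{Step 2:} we have
\begin{equation}\label{lower}
\beta_\pm\geqslant\frac R6\Big(\frac{\ell^\pm}{2R}\Big)^3,\qquad R\leqslant2,\qquad2\mathfrak d\geqslant\Big(\frac{13}{14}R-1\Big)_+^2.
\end{equation}

For any bar, $|\nabla\ell_q|^2=|p-q|^2-\ell_q^2\leqslant d^2-\ell_q^2$. So, if $\lambda(z)$ is the length of the longest bar of sign $\pm$, the function $\arcsin(\lambda/d)$ is $1$-Lipschitz on $\S^2$. Write $\ell^\pm=\max\lambda=d\sin\alpha$ with $\alpha\in[0,\frac\pi2]$. In polar coordinates around a maximum point of $\lambda$, we get
\[
\beta_\pm\geqslant\langle\lambda\rangle\geqslant\frac d2\int_0^\alpha\sin(\alpha-\gamma)\sin\gamma\,d\gamma=\frac d4(\sin\alpha-\alpha\cos\alpha)\geqslant\frac d{12}\sin^3\alpha.
\]
The last inequality follows by differentiating in $\alpha$, since $\alpha\sin\alpha\geqslant\sin^2\alpha\cos\alpha$.

Let $e$ be the direction of a diameter. Then $h(z)+h(-z)\geqslant2R|z\cdot e|$, and averaging gives $R\leqslant2$. Consider the even function $\psi(z)=13(z\cdot e)^{12}$. It satisfies
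\[
\langle\psi\rangle=1,\qquad\langle\psi^2\rangle=\frac{169}{25},\qquad\langle h\psi\rangle\geqslant R\,\big\langle|z\cdot e|\,\psi\big\rangle=\frac{13}{14}R.
\]
Its component of degree $2$ is $\psi_2=2(3(z\cdot e)^2-1)$, with $\langle\psi_2^2\rangle=\frac{16}5$. Its remaining components have degree at least $4$ and total mean square $\frac{64}{25}$. By \eqref{wirtinger}, $\mathfrak d\geqslant2\langle h_2^2\rangle+9\sum_{k\geqslant4}\langle h_k^2\rangle$. The Cauchy--Schwarz inequality now yields
\[
\big(\langle h\psi\rangle-1\big)^2\leqslant\Big(\frac12\cdot\frac{16}5+\frac19\cdot\frac{64}{25}\Big)\mathfrak d=\frac{424}{225}\,\mathfrak d\leqslant2\mathfrak d.
\]

\medskip
\noindent\textbf{Step 3:} conclusion.

By \eqref{three},
\[
(m+t-1)^2+(m-1)^2=(1+2\beta_++\xi)^2+(\beta+\xi)^2\geqslant1+\beta^2+4\beta_++2(1+\beta)\xi+2\xi^2.
\]
Put $y=\frac12\Lambda-1-\beta$. In view of the bound for $a$, it is enough to show that $2y\xi-2\xi^2\leqslant\mathfrak d+4\beta_+$. As $\xi\geqslant0$, this follows from
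\begin{equation}\label{goal}
y_+^2\leqslant2\mathfrak d+8\beta_+.
\end{equation}
Write $\Lambda=2R(u+v)$ with $0\leqslant2Ru\leqslant\ell^-$ and $0\leqslant2Rv\leqslant\ell^+$. Then $u+v\leqslant1$, and \eqref{lower} gives $\beta_-\geqslant Ru^3/6$ and $\beta_+\geqslant Rv^3/6$. Since $u-u^3/6$ is increasing on $[0,1]$, we may replace $u$ by $1-v$ to obtain
\[
y\leqslant\theta R-1,\qquad\theta=\frac56+\frac{v(1-v)}2.
\]
Note that $\theta R-1\leqslant1$. Hence
\[
y_+^2-2\mathfrak d\leqslant(\theta R-1)_+^2-\Big(\frac{13}{14}R-1\Big)_+^2\leqslant2R\Big(\theta-\frac{13}{14}\Big)_+=R\Big(v(1-v)-\frac4{21}\Big)_+.
\]
Finally, $v^3\geqslant\frac v3-\frac2{27}$ for $v\geqslant0$, so that
\[
v(1-v)-\frac43v^3\leqslant\frac59v-v^2+\frac8{81}\leqslant\frac{25}{324}+\frac8{81}=\frac{19}{108}<\frac4{21}.
\]
Thus $y_+^2-2\mathfrak d\leqslant\frac43Rv^3\leqslant8\beta_+$, which is \eqref{goal}.
\end{proof}

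\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

Inequality \eqref{main} can be written $T\geqslant\rho(8\pi-W)$. We treat separately the cases $W\geqslant8\pi$ and $W<8\pi$, and we then return to Problem \eqref{helfrich}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
\textbf{Step 1:} if $W\geqslant8\pi$, then $T>\rho(8\pi-W)$, whatever the genus.

If $\hb\leqslant\rho$, Theorem \ref{thm_width} gives $T>\hb(8\pi-W)\geqslant\rho(8\pi-W)$. If $\hb>\rho$, we use Corollary \ref{coro_plus} together with $M\leqslant\sqrt{AW}=\rho\sqrt{4\pi W}\leqslant\rho W$. This gives $T\geqslant8\pi\hb-M>\rho(8\pi-W)$.

\medskip
\noindent\textbf{Step 2:} the case $W<8\pi$.

Scale $\Sigma$ so that $\hb=1$, keep the notation \eqref{normalized}, and set
\[
\eta=2-\frac W{4\pi}\in\,]0,1],\qquad\delta=2-m,\qquad e=m+t-2,\qquad s=2e+e^2.
\]
Then $t=\delta+e$, and we must prove that $t\geqslant\eta\sqrt a$. Corollary \ref{coro_plus} gives $e\geqslant0$ and, since $t\leqslant m$, also $\delta\leqslant1$. Proposition \ref{prop_ABP} gives $\eta\leqslant\delta$; in particular $t>0$. Theorem \ref{thm_area} reads
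\[
a\leqslant1+s+(1-\delta)^2=s+(1-\delta)+(1-\delta+\delta^2).
\]
Integrating $H^2\geqslant2|H|-1$, we also find
\[
\eta\leqslant2-2m+a\leqslant\delta^2+s.
\]
Multiply the three terms in the bound for $a$ by $\eta$. Use $\eta\leqslant\delta^2+s$ in the second product and $\eta\leqslant\delta$ in the other two:
\[
\eta a\leqslant\delta s+(1-\delta)(\delta^2+s)+(1-\delta+\delta^2)\delta=\delta+s.
\]
Therefore
\begin{equation}\label{chain}
\eta^2a\leqslant\delta(\delta+s)=t^2-(1-\delta)e^2\leqslant t^2,
\end{equation}
which proves \eqref{main}.

If equality holds in \eqref{chain}, then $\eta=\delta$ and $(1-\delta)e=0$. If we had $\delta<1$, then $e=0$ and $\delta=\eta\leqslant\delta^2$, which is impossible. So $\eta=\delta=1$, that is $W=4\pi$, and $\Sigma$ is a round sphere. Conversely, round spheres give equality.

\medskip
\noindent\textbf{Step 3:} the Canham--Helfrich energy.

Let $\Sigma$ have area $A_0$, and put $c=H_0\rho_0$, $\omega=W/4\pi$ and $\tau=T/\sqrt{4\pi A_0}$. Then
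\[
\frac{\mathcal E(\Sigma)}{4\pi}=\omega-2c\tau+c^2,
\]
and the round sphere gives the value $(1-c)^2$. If $-\frac12\leqslant c\leqslant0$, then
\[
\omega-2c\tau=(1+2c)\,\omega-2c\,(\omega+\tau)\geqslant(1+2c)-4c=1-2c,
\]
by Willmore's inequality and \eqref{main}. If $0\leqslant c\leqslant1$, then $\tau\leqslant\sqrt\omega$ gives $\omega-2c\tau+c^2\geqslant(\sqrt\omega-c)^2\geqslant(1-c)^2$. In both cases equality holds only for the round sphere.

By Theorem \ref{thm_sharp}, proved below, there are embedded spheres with $(\omega,\tau)$ arbitrarily close to $(2,0)$. If $c<-\frac12$, then $2<1-2c$, and after rescaling they have less energy than the round sphere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro_DLM}]
Assume that $\rho=1$, and let $g$ be the genus. By the Gauss--Bonnet theorem,
\[
\int_\Sigma|\mathring\II|^2dA=2W-8\pi(1-g),\qquad\int_\Sigma|\II-\mathrm{Id}|^2dA=\int_\Sigma|\mathring\II|^2dA+2(W-2T+4\pi).
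\]
The assertion is therefore equivalent to $T\geqslant8\pi-W-6\pi g$. For $g=0$ this is \eqref{main}. For $W\geqslant8\pi$ it follows from Step 1 above. For $g\geqslant1$ and $W<8\pi$, the right-hand side is negative, while $T>0$ by Theorem \ref{thm_width}. Along spheres with $W\to8\pi$ and $T\to0$, the two integrals tend to $8\pi$ and $32\pi$, so the constant is optimal.
\end{proof}

\begin{remark}\label{rem_genus}
We do not know whether \eqref{main} holds for surfaces of positive genus with $W<8\pi$. A slightly weaker statement follows from two known results: $M\geqslant\sqrt{4\pi A}$ \cite{LiLi}, and $W\geqslant2\pi^2$ in positive genus \cite{MarquesNeves}. For $\omega<2$, the first one and Section \ref{sec_width} give $\tau\geqslant T/M\geqslant2/\omega-1$. The second one then gives $\omega-1\geqslant\frac\omega2(1-\tau)\geqslant\frac\pi4(1-\tau)$ whenever $\tau\leqslant1$. Together with Steps 1 and 3, this shows that the round sphere minimizes \eqref{helfrich} among surfaces of all genera for $-\frac\pi8\leqslant H_0\rho_0\leqslant1$.
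\end{remark}

\section{Proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

It is enough to construct $C^{1,1}$-surfaces, which can then be smoothed near their junctions.

\subsection{A sphere with a spherical cavity}

Spheres joined by catenoidal necks are classical; see for instance \cite{MullerRoger}. A double sphere with a different neck appears in \cite{DHMT}.

For small $\epsilon>0$, take the part $|x_3|\leqslant\epsilon\vartheta$ of the catenoid $\sqrt{x_1^2+x_2^2}=\epsilon\cosh(x_3/\epsilon)$, where $\epsilon\cosh^2\vartheta=1$. Along each boundary circle it is tangent to a unit sphere centred on the axis. Closing it with the large caps of these two spheres gives an embedded dumbbell. As $\epsilon\to0$, the area of the neck tends to zero, the caps converge to the unit spheres centred at $\pm e_3$, and $W\to8\pi$.

Fix $k\in\,]0,2[$ and apply the inversion centred at $ke_3$, which preserves $W$. The two limiting spheres are mapped to spheres of radii $1/(k(2-k))$ and $1/(k(2+k))$, the second lying inside the first. The image surface bounds the region between the images of the two caps. We rescale it so that the outer radius tends to $1$. The inner radius then tends to $r=(2-k)/(2+k)$, which is an arbitrary number in $]0,1[$. In the limit, $H=1$ on the outer cap and $H=-1/r$ on the inner one. The image of the neck has vanishing area and bounded Willmore energy, so its contribution to $T$ and $M$ tends to zero. This gives the limits stated in Theorem \ref{thm_sharp}.

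\subsection{Negative total mean curvature just above $8\pi$}

We use the cubic term in the expansion of $T$, which is also behind the examples in \cite{CEK}. Choose a smooth function $f\geqslant0$ with compact support in $]0,\infty[$ and $\int(f')^3>0$. For this, let $f$ rise steeply and decrease slowly. The radial graph $x_3=\alpha f\big(\sqrt{x_1^2+x_2^2}\big)$, with its upward normal, satisfies
\[
\int H\,dA=-\frac\pi3\alpha^3\int_0^\infty(f')^3+O(\alpha^5),\qquad\int H^2dA=O(\alpha^2).
\]
Fix $\alpha>0$ so small that the first integral is a negative number $-\gamma$ and the second is less than $\varepsilon/2$.

Add to the unit sphere an outward copy of this ridge, scaled by a factor $\mu$. As $\mu\to0$, this changes $T$ by $-\gamma\mu+o(\mu)$, and it changes $W$ by less than $\varepsilon/2+o(1)$. Fix $\mu$ so small that $T$ strictly decreases and $W$ increases by less than $3\varepsilon/4$.

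Now make this modification on the outer cap of the surfaces constructed above, away from the neck. The surfaces remain embedded, because the ridge points outward. Taking $r$ close to $1$, and then $\epsilon$ small, we obtain $T<0$ and $W<8\pi+\varepsilon$. \qed

\end{document}
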